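\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,euscript}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Theorem}[thm]{Theorem}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Lemma}[thm]{Lemma}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\scrA}{\EuScript{A}}
\newcommand{\scrB}{\EuScript{B}}
\newcommand{\scrC}{\EuScript{C}}
\newcommand{\scrF}{\EuScript{F}}
\newcommand{\scrH}{\EuScript{H}}
\newcommand{\scrM}{\EuScript{M}}
\newcommand{\scrT}{\EuScript{T}}
\newcommand{\scrU}{\EuScript{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Quad}{\operatorname{Quad}}
\newcommand{\Zer}{\operatorname{Zer}}

\title{Holomorphic quadratic differentials and the Fukaya category}
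\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\parindent0em
\parskip0.8em

\begin{abstract}
We prove Smith's conjecture that the moduli space of holomorphic quadratic
differentials with simple zeroes is a space of stability conditions, modulo
autoequivalences, on the Fukaya category of a non-exact Calabi-Yau threefold.
The stability conditions are defined on the whole category. Their central
charges are periods, and their stable objects match the compact special
Lagrangian submanifolds, in accordance with conjectures of Thomas-Yau and Joyce.
\end{abstract}

\section{Introduction}

A holomorphic quadratic differential $\psi$ with simple zeroes, on a closed
Riemann surface $S$ of genus $g\geq 2$, defines a quasi-projective Calabi-Yau
threefold $Y_\psi$ fibred over $S$ in affine quadrics \cite{DDDHP}. For the
analogous threefolds attached to differentials with poles, Smith \cite{Smith}
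found subcategories of the Fukaya category described by quivers with potential,
whose stability conditions are then known from \cite{BrSm}. He explained why
these quivers are not available in the holomorphic case, and conjectured
\cite[Section 1.4]{Smith} that the moduli space of holomorphic differentials is
nevertheless a space of stability conditions on the Fukaya category, modulo
autoequivalences. This paper proves that conjecture. No subcategory has to be
singled out, and the stable objects can be compared with all of the compact
special Lagrangians in the threefold.

We work over the Novikov field $\Lambda$ with complex coefficients and real
exponents, which is algebraically closed.

\subsection{Surfaces and differentials}

Let $\Quad_g$ be the moduli space of pairs $(S,\psi)$ as above. It is connected,
of complex dimension $6g-6$. The differential gives $S$ a flat metric, with cone
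angle $3\pi$ at each point of the set $\Zer$ of its $4g-4$ zeroes. A
\emph{saddle connection} is a straight segment, in any direction, with ends on
$\Zer$ and interior disjoint from $\Zer$. Simple closed geodesics avoiding
$\Zer$ come in parallel families, each of which sweeps out a maximal
\emph{cylinder}. A graded geodesic has a \emph{phase} $\theta\in\bR$, for which
$e^{-i\pi\theta}\sqrt\psi$ is real along it.

\subsection{The threefolds}

Set
\[
Y_\psi=\big\{(q_1,q_2,q_3)\in K_S^{\oplus 3}\ \big|\ q_1^2+q_2^2+q_3^2=\psi\big\}.
\]
In a local co-ordinate, write $q_j=u_j\,dz$ and $\psi=f(z)\,dz^2$. The residues
\[
\Omega_\psi=\frac1{2\pi}\operatorname{Res}
\frac{du_1\wedge du_2\wedge du_3\wedge dz}{u_1^2+u_2^2+u_3^2-f(z)}
\]
patch to a holomorphic volume form. Let $X_\psi$ be the closure of $Y_\psi$ in
$\bP=\bP(K_S^{\oplus3}\oplus\mathcal O)$. It is smooth, and the divisor at
infinity $\Delta_\infty$ is the product of $S$ with a conic. The group $SO(3)$
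acts on all of these data. We fix a K\"ahler class on $\bP$, and let $\omega$ be
any $SO(3)$-invariant K\"ahler form on $X_\psi$ in the induced class. The
symplectic manifold $Y=(Y_\psi,\omega)$ does not depend on the point of
$\Quad_g$, and it is not exact.

The objects of the Fukaya category $\scrF(Y)$ are closed graded Lagrangians,
possibly immersed, whose lifts to the universal cover of $Y$ are embedded and
exact; see Section \ref{Sec:Fukaya}. These include all embedded graded spin
Lagrangians $L$ for which $\omega$ vanishes on $\pi_2(Y,L)$, so in particular
all Lagrangian spheres. Write $\D\scrF(Y)$ for the homotopy category of twisted
complexes. An arc $\gamma$ between zeroes of $\psi$ defines a \emph{matching
sphere} $L_\gamma$, and a closed geodesic $\gamma$ defines a Lagrangian
$L_\gamma\cong S^1\times S^2$.

\subsection{The results}

Stability conditions are required to have the support property with respect to
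homology classes in $H_3(Y;\bQ)$.

\begin{Theorem}\label{Thm:Main}
The category $\D\scrF(Y)$ is split-closed, and is generated by $18(g-1)$
matching spheres. Its space of stability conditions has a connected component
$\Stab_\Delta$ for which
\[
\Stab_\Delta/\Aut_\Delta\ \cong\ \Quad_g
\]
as complex spaces. Here $\Aut_\Delta$ is the group of autoequivalences
preserving $\Stab_\Delta$, modulo those acting trivially on it. Every element of
$\Aut_\Delta$ is induced by a graded symplectomorphism. A point of
$\Stab_\Delta$ over $\psi$ gives a stability condition $\sigma_\psi$ on
$\D\scrF(Y_\psi)$ with central charge $L\mapsto\int_L\Omega_\psi$.
\end{Theorem}

A Lagrangian in $Y_\psi$ is \emph{special} of phase $\theta$ if
$e^{-i\pi\theta}\Omega_\psi$ is real along it. The next result is the
correspondence between stability and special Lagrangian geometry predicted in
\cite{TY,Joyce}.

\begin{Theorem}\label{Thm:TY}
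Let $(S,\psi)\in\Quad_g$.
\begin{enumerate}
\item Up to covers, the closed connected immersed special Lagrangians in
$Y_\psi$ are the $L_\gamma$ for $\gamma$ a saddle connection or a simple closed
geodesic. Each of these, with any brane structure, is $\sigma_\psi$-stable of
the same phase.
\item The $\sigma_\psi$-stable objects of phase $\theta$ comprise the special
Lagrangian spheres of that phase, and one family parametrized by $\Lambda^*$ for
each cylinder of that phase. This family contains the special Lagrangian
$S^1\times S^2$'s which lie over the cylinder.
\item A Lagrangian sphere in $Y_\psi$ is quasi-isomorphic to a special
Lagrangian if and only if it is $\sigma_\psi$-stable.
\end{enumerate}
\end{Theorem}

We also obtain the holomorphic case of another expectation of \cite{Smith}.

\begin{Theorem}\label{Thm:Spheres}
Every embedded Lagrangian sphere in $Y$ is quasi-isomorphic to the matching
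sphere of an embedded arc.
\end{Theorem}

The proofs compute no higher $A_\infty$-product. Let $\scrA$ be the wrapped
Fukaya category of the surface $S\setminus\Zer$. Since $\scrA$ is glued together
along a graph, a functor out of it amounts to one exact triangle for each face
of a triangulation. Dehn twists supply such triangles in $Y$, and so define
$G:\scrA\to\D\scrF(Y)$. This functor is neither full nor faithful. However, a
calculation in cohomology shows that it differs from a fully faithful functor by
a single copy of the diagonal bimodule, twisted by a local system and placed in
degree three. That is too high a degree to affect the heart of a t-structure, so
stability conditions pass from $\scrA$ to the subcategory generated by the image
of $G$. Finally, rotating $\psi$ shows that a product of Dehn twists acts as a
shift, which forces that subcategory to be everything.

\subsection{Context}

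We rely on the theorem of Haiden, Katzarkov and Kontsevich \cite{HKK}, which
constructs stability conditions on $\scrA$ from flat surfaces. The closest
earlier work is Haiden's \cite{Haiden}. Using a curved deformation of $\scrA$,
he built an algebraic CY$_3$ category whose stability conditions are quadratic
differentials on a closed surface, and computed its Donaldson-Thomas invariants.
The idea of transferring stability from $\scrA$ (Lemma \ref{Lem:Transfer}) is
his, and the exact sequence of Proposition \ref{Prop:LES} is modelled on a
property of his category. What is new here is that this structure is present in
the Floer theory of $Y$ and controls all of it. We do not use, or prove, an
equivalence with Haiden's category. Related algebraic categories are studied in
\cite{CHQ}, and symplectic consequences of stability conditions in the
meromorphic case in \cite{KSW}.

That geodesics lift to special Lagrangians goes back to \cite{SV,TY}. The
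generation argument is Seidel's \cite[Corollary 5.8]{FCPLT}, applied to a pencil
of quadratic differentials. The tilting argument for Theorem \ref{Thm:Spheres}
is due to Hara and Wemyss \cite{HW}. Section \ref{Sec:Open} lists the parts of
Joyce's programme which we do not address.

\section{Background}

\subsection{Categories from flat surfaces}\label{Sec:HKK}

Fix a point $(S,\psi_0)\in\Quad_g$; we specify it in Section \ref{Sec:Tri}. A
\emph{marking} of another point is an isotopy class of identification with
$(S,\Zer)$, together with a homotopy between the two horizontal line fields. Let
$\scrM$ be the connected component of the space of marked differentials which
contains $\psi_0$. Then $\Quad_g=\scrM/\Gamma$, where $\Gamma$ is the group of
graded mapping classes of $(S,\Zer)$ which preserve $\scrM$. Every element of
$\Gamma$ is the monodromy of an orbifold loop in $\Quad_g$.

Let $\scrA$ be the pretriangulated topological Fukaya category of
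$S\setminus\Zer$ over $\Lambda$, graded by the line field of $\psi_0$ and fully
wrapped at the punctures. Graded mapping classes act on it. A graded arc $a$
with ends on $\Zer$ defines an object $X_a$. We need three facts from
\cite{HKK}. Triangulations will always have vertex set $\Zer$.

(A1) If $a,b$ are edges of a triangulation, $\Hom^*(X_a,X_b)$ has a basis
consisting of the anticlockwise \emph{angles} from an end of $a$ to an end of
$b$, together with the identity if $a=b$. Angles may wind any number of times
around the zero. Up to sign, two angles compose to their concatenation if they
are consecutive, and to zero otherwise. If $a,b$ are saddle connections of
phases $\theta_a,\theta_b$, an angle $\alpha$ of size $|\alpha|$ has degree
$|\alpha|/\pi+\theta_a-\theta_b$.

(A2) The three corners of a face form an exact triangle. The category $\scrA$ is
the homotopy colimit, over the dual graph of the triangulation, of one copy of
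the derived category of the $A_2$-quiver for each face and one copy of that of
$\Lambda$ for each edge \cite[Theorem 3.1]{HKK}.

(A3) Each $\psi\in\scrM$ defines a stability condition on $\scrA$, with central
charge $\int\sqrt\psi$. Its stable objects of phase $\theta$ are the saddle
connections of phase $\theta$, and the \emph{bands}: the core curves of
cylinders of phase $\theta$, equipped with a rank one local system. This
identifies $\scrM$ with a connected component of $\Stab(\scrA)$
\cite[Theorems 5.2 and 5.3]{HKK}.

For a morphism of degree $d$ between objects of phases $\theta$ and $\theta'$,
we call $d+\theta'-\theta$ its \emph{weight}. The weight is unchanged by shifts.
An angle has weight $|\alpha|/\pi$, and the weights in an exact triangle add up
to $1$.

A rank one local system on $S\setminus\Zer$ defines an autoequivalence of
$\scrA$, which we call a \emph{twist}. It rescales the angles. So it fixes the
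object associated to an arc, and changes only the local system on a band. By
(A3), twists fix every point of $\scrM$.

\begin{Lemma}\label{Lem:Functors}
Let $\scrC$ be a split-closed pretriangulated $A_\infty$-category. Fix a
triangulation, and for each graded edge $a$ an object $E_a$ with
$\Hom^0(E_a,E_a)=\Lambda$.
\begin{enumerate}
\item Suppose given, for each face, an exact triangle among the corresponding
$E_a$, whose morphisms have the degrees of the corners. Then there is a functor
$\scrA\to\scrC$ taking $X_a$ to $E_a$, and each corner to a non-zero scalar
multiple of the given morphism.
\item If two functors take each $X_a$ to $E_a$, and their values on each corner
agree up to a non-zero scalar, then they differ by a twist.
\end{enumerate}
\end{Lemma}

\begin{proof}
By (A2), a functor consists of a functor on each face category, and an
isomorphism between the two resulting objects for each edge. There are no
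further conditions, because the indexing space is a graph. A functor on a face
category is determined up to isomorphism by the image of one corner, and it
takes the third side to the cone. This gives (1). In (2), the two functors are
isomorphic on each face. Having fixed such isomorphisms, their gluing data
differ by an element of $\Lambda^*$ for each edge. That is a local system on the
dual graph, which is a deformation retract of $S\setminus\Zer$.
\end{proof}

\subsection{Geodesic triangulations}\label{Sec:Tri}

A triangulation is \emph{geodesic} if its edges are saddle connections. Every
saddle connection is an edge of one, and any two geodesic triangulations of the
same flat surface are related by flips in convex quadrilaterals \cite{Tahar}. A
geodesic triangulation remains geodesic for nearby points of $\scrM$. Every
triangulation has $18(g-1)$ edges.

The universal cover $\widetilde S$ is a CAT(0) space, so geodesics in it are
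determined by their end-points. Hence a saddle connection lifts to an embedded
arc, and two different lifted saddle connections have at most one end-point in
common.

We now choose $\psi_0$. The surface of a regular tetrahedron with unit edges is
the flat surface of a quadratic differential with four simple poles. Take a
cyclic triple cover, totally branched at the four vertices. It has genus two,
and the pulled-back differential is holomorphic with simple zeroes. Let
$(S,\psi_0)$ be an unbranched cover of this of degree $g-1$, and let $T$ be its
triangulation by equilateral triangles. Each edge of $T$ has distinct
end-points, and two edges which form a corner have exactly one end-point in
common. The edges are the shortest saddle connections of $\psi_0$.

\subsection{Transferring stability conditions}

The following is a version of Haiden's argument in \cite{Haiden}.

\begin{Lemma}\label{Lem:Transfer}
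Let $G:\scrT\to\scrT'$ be an exact functor whose image generates $\scrT'$ as a
triangulated category. Suppose that there are an autoequivalence $\Phi$ of
$\scrT$ and exact sequences
\begin{equation}\label{Eqn:LES}
\Hom^{i-3}(\Phi X,X')\to\Hom^i(X,X')\xrightarrow{\,G\,}\Hom^i(GX,GX')
\to\Hom^{i-2}(\Phi X,X')
\end{equation}
for all $X,X'$ and $i$. Let $\scrU$ be a connected component of $\Stab(\scrT)$
which $\Phi$ fixes pointwise. Then $\scrT'$ is split-closed, and $G$ identifies
the Grothendieck groups. Each $\sigma\in\scrU$ induces a stability condition
$G\sigma$ on $\scrT'$, with the same central charge, such that $G$ is an
equivalence between the categories of semistable objects of each phase. This
identifies $\scrU$ with a connected component of $\Stab(\scrT')$.
\end{Lemma}

\begin{proof}
Let $\scrH$ be the heart of $\sigma$, so that $\Phi\scrH=\scrH$. For
$X,X'\in\scrH$ and $i\leq1$, the outer terms of \eqref{Eqn:LES} vanish. So $G$
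embeds $\scrH$ as a full subcategory which has no negative Ext groups and is
closed under extensions. The cone of a morphism in $G\scrH$ is an extension of
an object of $G\scrH$ by one of $G\scrH[1]$, because this holds in $\scrH$.
Since $G\scrH$ generates, it is the heart of a bounded t-structure on $\scrT'$
\cite[1.3.13--1.3.14]{BBD}. In particular $\scrT'$ is split-closed
\cite{LeChen}, and $K_0(\scrT')=K_0(\scrH)=K_0(\scrT)$. The Harder-Narasimhan
and support properties refer only to the abelian category and its central
charge, so we obtain $G\sigma$.

The functor $G$ preserves Harder-Narasimhan filtrations and kills no non-zero
object. It follows that $\sigma\mapsto G\sigma$ is injective, and preserves the
distance between slicings. It commutes with the central charge maps, so it is a
local isomorphism \cite{Bridgeland}. Suppose that $G\sigma_n\to\sigma'$. The
support property holds with a uniform constant near $\sigma'$, and therefore
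for the $\sigma_n$ with $n$ large. By the deformation theorem of
\cite{Bridgeland}, the central charge of $\sigma'$ then lifts to a point
$\sigma\in\scrU$ close to $\sigma_n$, for large $n$. Local injectivity of the
central charge map gives $G\sigma=\sigma'$. So the image is closed.
\end{proof}

\section{Threefolds}

\subsection{Topology}

For $z\in S$ let $O_z=\{\sqrt{\psi(z)}\,x\mid x\in S^2\subset\bR^3\}$. This is
an $SO(3)$-orbit in the fibre over $z$. It is a two-sphere, except that over a
zero it is the node of the fibre. Any point of a fibre can be written as
$e^{i\vartheta}(x+iy)$, with $x,y\in\bR^3$ orthogonal and $|x|\geq|y|$. Its
orbit is three-dimensional unless $y=0$. Let $N=\bigcup_zO_z$, so that
$N/SO(3)=S$.

\begin{Lemma}\label{Lem:Topology}
We have $\pi_1(Y)=\pi_1(S)$, and the universal cover $\widetilde Y$ is
$2$-connected. The group $H_3(Y;\bQ)$ has rank $6g-6$, is spanned by the
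matching spheres of the edges of $T$, and has non-degenerate intersection form.
\end{Lemma}

\begin{proof}
Shrinking $y$ while fixing $|x|^2-|y|^2$ retracts $Y$ fibrewise onto $N$. Over a
disc containing at least one zero, $N$ retracts onto the part over a tree
joining the zeroes. That part is homotopy equivalent to a wedge of
three-spheres. This gives the first statement. As in \cite[Section 3.4]{Smith},
$H_3(N;\bQ)$ with its intersection form is the anti-invariant part of
$H_1(\widehat S;\bQ)$, where $\widehat S$ is the double cover defined by
$\sqrt\psi$. The lifts of the edges of $T$ span that space.
\end{proof}

In particular, the pullback of $\omega$ to $\widetilde Y$ is exact.

\subsection{Invariant Lagrangians}

For a curve $\gamma$ in $S$, closed or with ends on $\Zer$, set
$L_\gamma=\bigcup_{z\in\gamma}O_z$. An invariant closed two-form on
$\gamma\times S^2$ is a constant multiple of the area form of $S^2$. Since
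$\omega$ integrates to zero over $O_z$, it follows that $L_\gamma$ is
Lagrangian. A direct calculation gives
\begin{equation}\label{Eqn:Volume}
\Omega_\psi|_{L_\gamma}=\pm\tfrac1{4\pi}\,\sqrt\psi\wedge\mathrm{vol}_{S^2}.
\end{equation}
So gradings of $\gamma$ are the same as gradings of $L_\gamma$, with the same
phase function.

Near a zero, take a co-ordinate with $\psi=z\,dz^2$. Then $Y_\psi$ is locally
$\bC^3$, with $z=\sum u_j^2$, and the Lagrangian over the ray $\arg z=2\beta$ is
$e^{i\beta}\bR^3$. The flat angle between the rays $\arg z=0$ and
$\arg z=2\beta$ is $3\beta$.

\begin{Lemma}\label{Lem:SLag}
A closed connected immersed special Lagrangian $L$ in $Y_\psi$ is a cover of
$L_\gamma$, for a saddle connection or simple closed geodesic $\gamma$.
Conversely, every such $L_\gamma$ is special.
\end{Lemma}

\begin{proof}
Let $\mu$ be a component of the moment map of the $SO(3)$-action. Its flow
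preserves $\omega$ and $\Omega_\psi$. Linearising the special Lagrangian
equation gives $d\big(|\Omega_\psi|*d(\mu|_L)\big)=0$, so $\mu$ is constant on
the closed manifold $L$. Hence the flow is tangent to $L$, and $L$ is a union of
isotropic orbits. An isotropic orbit lies in a fibre, so it has dimension at
most two and is one of the $O_z$. Thus $L$ lies over a curve. By
\eqref{Eqn:Volume}, the Lagrangian over a curve is special exactly when the
curve has constant phase. A smooth invariant branch through a node is a disc
lying over a single ray, so the curve ends at any zero it meets.
\end{proof}

\subsection{Families}\label{Sec:Families}

Along a path in $\scrM$, the pairs $(X_\psi,\Delta_\infty)$ form a smooth family
with $SO(3)$-action, and with invariant K\"ahler forms in a constant cohomology
class. The equivariant relative Moser theorem gives equivariant
symplectomorphisms between them. These preserve $N$, which is the union of the
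orbits of dimension at most two, and the maps they induce on $N/SO(3)$ are the
markings. They are graded, by continuity of $\Omega_\psi$ along the path.

We set $Y=Y_{\psi_0}$, and identify $Y_\psi$ with $Y$ in this way for
$\psi\in\scrM$. The Lagrangian over a graded curve then goes to the Lagrangian
over the corresponding graded curve. In particular, each $f\in\Gamma$ is covered
by a graded symplectomorphism $F_f$ of $Y$ with $F_f(L_\gamma)=L_{f(\gamma)}$.

\section{Floer theory}

\subsection{Fukaya category generalities}\label{Sec:Fukaya}

A \emph{brane} is a closed connected Lagrangian immersion $L\to Y$ with the
following property: the cover of $L$ defined by the kernel of
$\pi_1(L)\to\pi_1(Y)$ lifts to an exact embedded Lagrangian in $\widetilde Y$.
It carries a grading, a spin structure and a unitary rank one local system. If
$\gamma$ is a graded arc whose lift to $\widetilde S$ is embedded, or a simple
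closed geodesic, then $L_\gamma$ is a brane.

We use tame almost complex structures on $X_\psi$ for which $\Delta_\infty$ is a
complex submanifold, and Hamiltonian perturbations with compact support in $Y$.
A holomorphic sphere in $\Delta_\infty$ represents a positive multiple of the
conic, so it has positive intersection number with $\Delta_\infty$. By
positivity of intersections, a Gromov limit of curves in $Y$ therefore remains
in $Y$; compare \cite[Section 4.1]{Smith}. Curves lift to $\widetilde Y$, where
their boundary conditions are embedded and exact, so there are no sphere, disc
or teardrop bubbles. The construction of \cite{FCPLT} therefore defines a graded
$A_\infty$-category $\scrF(Y)$, with curves weighted by their areas. It is
invariant under the identifications of Section \ref{Sec:Families}.

The same construction defines the category $\scrF(\widetilde Y)$ of closed exact
Lagrangians upstairs. Projection is an $A_\infty$-functor from it to $\scrF(Y)$.
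If $L,L'$ have compact lifts $\widetilde L,\widetilde L'$, then
\begin{equation}\label{Eqn:Cover}
HF^*(L,L')=\bigoplus_{h\in\pi_1(S)}HF^*(\widetilde L,h\widetilde L').
\end{equation}

We take the grading conventions of \cite{Joyce}. At a transverse intersection of
Lagrangians with phases $\theta$ and $\theta'$, the generator of $CF^*(L,L')$
has weight $(\beta_1+\beta_2+\beta_3)/\pi$, where $\beta_j\in(0,\pi)$ are the
characteristic angles from $L$ to $L'$. Weights are thus positive. After a small
perturbation, this shows that for special branes
\begin{equation}\label{Eqn:Vanishing}
HF^0(L,L')=0\qquad\text{if }\theta>\theta'.
\end{equation}

We also use Seidel's exact triangle. For an embedded Lagrangian sphere $V$, with
Dehn twist $\tau_V$, and a brane $L$, it reads
\begin{equation}\label{Eqn:Dehn}
HF^*(V,L)\otimes V\to L\to\tau_V(L).
\end{equation}
See \cite{SeidelLES} and \cite[Corollary 17.17]{FCPLT}, and \cite{Oh} for
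Novikov coefficients. It holds in both $Y$ and $\widetilde Y$: the role of
exactness is played by the absence of bubbles and by the Novikov weights. The
Dehn twist in an embedded matching sphere can be taken $SO(3)$-equivariant. It
then covers the half-twist in the corresponding arc \cite[Lemma 16.13]{FCPLT}.

\subsection{Angles and triangles}

In this subsection, fix a point $\psi\in\scrM$ and a geodesic triangulation for
it.

\begin{Lemma}\label{Lem:Angles}
For edges $a,b$, the group $HF^*(L_a,L_b)$ has a basis consisting of one element
$x_\alpha$ for each angle $\alpha$ from an end of $a$ to an end of $b$ with
$0<|\alpha|<3\pi$, together with a unit and a top class if $a=b$. The weight of
$x_\alpha$ is $|\alpha|/\pi$. Let $\alpha,\alpha'$ be consecutive such angles.
If $|\alpha|+|\alpha'|<3\pi$, then $x_{\alpha'}x_\alpha$ is a non-zero multiple
of $x_{\alpha'\alpha}$. If $|\alpha|+|\alpha'|=3\pi$, it is a non-zero multiple
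of the top class.
\end{Lemma}

\begin{proof}
Use \eqref{Eqn:Cover}. Two lifted edges are equal, or disjoint, or have exactly
one common end-point. The corresponding summand is $H^*(S^3)$, or zero, or is
generated by a single transverse intersection point at a node. In the last case
the three characteristic angles all equal $|\alpha|/3$, which gives the weight.

For the first product, the three lifted spheres pass through a common node, and
meet nowhere else. By exactness, a holomorphic triangle with all its corners at
the node has zero area, so it is constant. The tangent spaces are
$e^{i\beta_j}\bR^3$ with $\beta_0<\beta_1<\beta_2<\beta_0+\pi$. The linearised
operator at the constant triangle is injective, and has index zero since the
weights add. So this triangle contributes $\pm1$; compare
\cite[Section 4.5]{Smith}. The second product is non-zero by Poincar\'e duality,
because it pairs two one-dimensional Floer groups in $\widetilde Y$.
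\end{proof}

In particular, $HF^0(L_a,L_a)=\Lambda$ for every saddle connection $a$.

\begin{Lemma}\label{Lem:Faces}
Up to non-zero scalars, the classes $x_\alpha$ of the three corners of a face
form an exact triangle.
\end{Lemma}

\begin{proof}
Lift the face to $\widetilde S$. The half-twist in one side, or its inverse,
carries a second side to the third. By \eqref{Eqn:Dehn}, suitable shifts of the
three spheres form an exact triangle in $\widetilde Y$, in one of the two cyclic
orders. None of its morphisms vanishes, as the spheres are indecomposable. Each
lies in a one-dimensional Floer group. In one cyclic order they correspond to
the corners, of total weight $1$. In the other they correspond to the
complementary angles, of total weight $9-1=8$. So the first order is the one
which occurs. Now project to $Y$.
\end{proof}

\subsection{The functor}

Let $\scrB\subset\D\scrF(Y)$ be the triangulated subcategory generated by the
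spheres $L_a$, for $a$ an edge of $T$. By Lemmas \ref{Lem:Functors} and
\ref{Lem:Faces}, there is an $A_\infty$-functor
\[
G:\scrA\longrightarrow\scrB
\]
with $GX_a=L_a$, taking each corner $\alpha$ of $T$ to a non-zero multiple of
$x_\alpha$. It takes values in $\scrB$, rather than its split-closure, because
the $X_a$ generate $\scrA$.

\begin{Proposition}\label{Prop:LES}
There is a twist $\Phi$ of $\scrA$ for which $G$ fits into the exact sequences
\eqref{Eqn:LES}.
\end{Proposition}

\begin{proof}
We first compute $G$ on morphisms between edges of $T$. Every angle is a product
of corners. By Lemma \ref{Lem:Angles}, an angle $\alpha$ with $|\alpha|<3\pi$
maps to a non-zero multiple of $x_\alpha$, and a full turn maps to a non-zero
multiple of the top class. Larger angles map to zero, since no Floer class has
weight greater than $3$. In particular, $G$ is onto on these morphism groups.

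An edge $a$ has two different end-points $p,q$. Let
$c_p,c_q\in\Hom^3(X_a,X_a)$ be the full turns around them. There is a unique
$\lambda_a\in\Lambda^*$ such that
\[
\kappa_a=c_p-\lambda_ac_q
\]
is killed by $G$. Composing $\kappa_a$ with an angle which starts on $a$ adds a
full turn to that angle, up to a non-zero scalar. For $b\neq a$, the kernel of
$G$ on $\Hom^*(X_a,X_b)$ has as a basis the angles larger than $3\pi$. For $b=a$
it has the basis $\kappa_a$, $c_p^j$, $c_q^j$, with $j\geq2$. In both cases,
composition with $\kappa_a$ is an isomorphism
\begin{equation}\label{Eqn:Kernel}
\Hom^{*-3}(X_a,X_b)\ \xrightarrow{\ \cong\ }\
\ker\big(G:\Hom^*(X_a,X_b)\to HF^*(L_a,L_b)\big).
\end{equation}

Let $K$ be the fibre of the map of $\scrA$-bimodules
$\hom(X,X')\to\hom(GX,GX')$. By surjectivity, $H^*K(X_a,X_b)$ is the right-hand
side of \eqref{Eqn:Kernel}. Under the Yoneda lemma, $\kappa_a$ defines a map of
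modules
\[
\hom(X_a,-)[-3]\longrightarrow K(X_a,-).
\]
By \eqref{Eqn:Kernel} it is a quasi-isomorphism on the generators $X_b$, hence
everywhere. So the modules $K(X,-)$ are corepresentable, first for the
generators and then for all $X$. They define an $A_\infty$-functor
$\Phi:\scrA\to\scrA$ with
\[
K(X,X')\simeq\hom(\Phi X,X')[-3],\qquad \Phi X_a=X_a.
\]
For a corner $\alpha$ from $a$ to $b$, the class $\Phi(\alpha)$ is determined by
$\Phi(\alpha)\circ\kappa_a=\pm\kappa_b\circ\alpha$. Both $\kappa_b\circ\alpha$
and $\alpha\circ\kappa_a$ are non-zero multiples of the angle obtained by adding
a full turn to $\alpha$. So $\Phi(\alpha)$ is a non-zero multiple of $\alpha$.
By Lemma \ref{Lem:Functors}(2), applied to $\Phi$ and the identity, $\Phi$ is a
twist. Finally, \eqref{Eqn:LES} is the long exact sequence of the fibre $K$.
\end{proof}

Twists fix $\scrM$ pointwise, so Lemma \ref{Lem:Transfer} applies. It shows that
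$\scrB$ is split-closed, and identifies $\scrM$ with a connected component
$\Stab_\Delta$ of $\Stab(\scrB)$. We write $\sigma_\psi$ for the point
corresponding to $\psi\in\scrM$.

Call a geodesic triangulation \emph{good} if $GX_a\simeq L_a$ for each of its
edges, and $G$ takes each of its corners $\alpha$ to a non-zero multiple of
$x_\alpha$. This depends only on the isotopy class of the triangulation.

\begin{Lemma}\label{Lem:Good}
Every geodesic triangulation of every $\psi\in\scrM$ is good. In particular,
$GX_\gamma\simeq L_\gamma$ for every saddle connection $\gamma$ of such a
$\psi$.
\end{Lemma}

\begin{proof}
We check that a flip preserves goodness. Let $a,b$ be the two sides of the
quadrilateral at one end of the old diagonal, and let $d$ be the new diagonal.
The angle $\alpha$ between $a$ and $b$ is a product of two old corners, and is
smaller than $\pi$. By Lemma \ref{Lem:Angles}, $G(\alpha)$ is a non-zero
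multiple of $x_\alpha$. The edges $a,b,d$ bound a new face. Comparing its exact
triangle in $\scrA$ with that of Lemma \ref{Lem:Faces} gives $GX_d\simeq L_d$,
and shows that $G$ has the required values on the other two corners of this
face. The second new face is treated in the same way. The two resulting
isomorphisms $GX_d\simeq L_d$ differ by a scalar.

So for a given $\psi$, either all geodesic triangulations are good or none is.
Both conditions are open in $\psi$. Since $\scrM$ is connected and $T$ is good,
the lemma follows.
\end{proof}

\subsection{Generation}

\begin{Proposition}\label{Prop:Generation}
Every brane belongs to $\scrB$. Hence $\scrB=\D\scrF(Y)$.
\end{Proposition}

\begin{proof}
Fix the complex structure on $S$, and take $\omega$ to be the restriction of a
$U(3)$-invariant K\"ahler form on $\bP$. Consider the family
\[
\big\{q_1^2+q_2^2+q_3^2=\psi\,t^2\big\}\ \subset\ \bP\times H^0(K_S^{\otimes2}),
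\]
where $t=0$ is the divisor at infinity, with the closed two-form pulled back
from $\bP$. Away from the singular members it has symplectic parallel transport.
This is $SO(3)$-equivariant. It fixes $\Delta_\infty$ pointwise, because the
equation is independent of $\psi$ to first order along $t=0$. Homotopic loops
have Hamiltonian isotopic monodromies. We compute the monodromy of the loop
$e^{i\vartheta}\psi_0$, $0\leq\vartheta\leq2\pi$, in two ways.

First, the differentials with a zero of order at least three have codimension at
least two in $H^0(K_S^{\otimes2})$, and the linear system has no base points. So
for generic $\psi_1$, the differentials $\psi_0$ and $\psi_1$ have no common
zero, and no member of the line $\{s\psi_0+\psi_1\}_{s\in\bC}$ has a zero of
order three or more. Over this line the family is a Lefschetz fibration. Its
critical points are the points $q=0$ over double zeroes. A large circle in the
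line is homotopic to our loop through differentials with simple zeroes. By the
Picard-Lefschetz formula, the monodromy is therefore Hamiltonian isotopic to a
product
\[
\rho=\tau_{V_1}\circ\cdots\circ\tau_{V_r}
\]
of Dehn twists in vanishing cycles. This holds as graded symplectomorphisms,
since the forms $\Omega_\psi$ extend without zeroes over the smooth points of
the singular fibres. Near its critical value, $V_j$ is the matching sphere of
the short saddle connection between two colliding zeroes. By Lemma
\ref{Lem:Good}, each $V_j$ belongs to $\scrB$.

Second, multiplication of $q$ by $e^{i\vartheta/2}$ maps $Y_{\psi_0}$ to
$Y_{e^{i\vartheta}\psi_0}$. This circle action on $\bP$ is Hamiltonian, so it
differs from parallel transport by a Hamiltonian flow. It multiplies the
holomorphic volume form by $e^{i\vartheta/2}$. After going twice around the loop
it is the identity, and has changed all phases by $2$. Thus
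\begin{equation}\label{Eqn:Shift}
\rho^2(L)\simeq L[\pm2]
\end{equation}
for every brane $L$.

By \eqref{Eqn:Dehn} and the octahedral axiom, for each $m\geq1$ there is a
morphism $L\to\rho^{2m}(L)\simeq L[\pm2m]$ whose cone lies in $\scrB$. For large
$m$ this morphism is zero, because $HF^*(L,L)$ is finite-dimensional. So $L[1]$
is a summand of an object of $\scrB$, and $\scrB$ is split-closed.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Generation and split-closure have been proved, and we have a component
$\Stab_\Delta\cong\scrM$.

\emph{Central charges.} The class map of $\scrA$ takes values in the homology of
$(S,\Zer)$ twisted by $\sqrt\psi$. Rationally, this is the anti-invariant
homology of $\widehat S$. So we obtain a homomorphism
$K_0(\scrB)\cong K_0(\scrA)\to H_3(Y;\bQ)$, taking $L_a$ to its homology class.
For any brane $L$, the Euler characteristics of the groups $HF^*(L_a,L)$ show
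that the image of $L$ has the same intersection numbers with the $L_a$ as $[L]$
does. By Lemma \ref{Lem:Topology}, the image is $[L]$. Now \eqref{Eqn:Volume}
shows that $\sigma_\psi$ has central charge $\int\Omega_\psi$.

\emph{Monodromy.} Let $f\in\Gamma$. The triangulation $f(T)$ is geodesic for
$f\psi_0$, so it is good. Hence the functors $F_f\circ G$ and $G\circ f$ agree
on the edges of $T$, and agree up to non-zero scalars on its corners. By Lemma
\ref{Lem:Functors}(2) they differ by a twist. Therefore
$F_f(\sigma_\psi)=\sigma_{f\psi}$ for all $\psi\in\scrM$. The same argument
shows that the stability condition on $\D\scrF(Y_\psi)$ does not depend on the
equivariant identification with $Y$.

\emph{Autoequivalences.} It remains to show that an autoequivalence $\Psi$
preserving $\Stab_\Delta$ acts on it as some $F_f$. Write
$\Psi\sigma_{\psi_0}=\sigma_\psi$. The least mass of a stable object is the
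least length of a saddle connection, since a cylinder is bounded by saddle
connections. So this length is $1$ for $\psi$, as it is for $\psi_0$. For an
edge $a$ of $T$, the object $\Psi L_a$ is stable, has mass $1$, and has no
self-extensions in degree one. Bands do have such extensions. So
$\Psi L_a\simeq L_{a'}$ for a saddle connection $a'$ of $\psi$, of length $1$
and with the same phase as $a$.

Two shortest saddle connections cannot cross in their interiors. Otherwise, the
shorter half of one and the shorter half of the other would form a path between
zeroes, of length at most $1$, with a corner at a smooth point of the metric.
Straightening it in $\widetilde S$ would produce a saddle connection of length
less than $1$. So the $18(g-1)$ saddle connections $a'$ have disjoint interiors,
and form an equilateral triangulation $T'$.

By Lemma \ref{Lem:Angles}, the morphisms of weight $1/3$ between edges of either
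triangulation have the corners as a basis. Between two given edges of $T$ there
is at most one corner. So $\Psi$ induces a bijection from the corners of $T$ to
those of $T'$. By Lemma \ref{Lem:Faces}, the third side of the face at a corner
is the cone of the corresponding morphism. Hence $a\mapsto a'$ takes faces to
faces, preserving cyclic orders. It also preserves phases, so it comes from an
isomorphism of graded flat surfaces. That is, there is an $f\in\Gamma$ with
$f\psi_0=\psi$ and $f(a)=a'$ for all $a$.

The autoequivalence $F_f^{-1}\Psi$ fixes $\sigma_{\psi_0}$ and every $L_a$. It
therefore acts trivially on central charges, and so on the connected space
$\Stab_\Delta$. We conclude that
$\Stab_\Delta/\Aut_\Delta=\scrM/\Gamma=\Quad_g$.
\end{proof}

\subsection{Special Lagrangians}

\begin{proof}[Proof of Theorem \ref{Thm:TY}]
Lemma \ref{Lem:SLag} classifies the special Lagrangians. By (A3) and Lemmas
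\ref{Lem:Transfer} and \ref{Lem:Good}, the stable objects are the spheres over
saddle connections and the images under $G$ of the bands. We call the latter
bands as well. Part (3) follows, since a Lagrangian sphere has $HF^1=0$, whereas
a band has non-trivial self-extensions. It remains to prove the following. If
$\gamma$ is a simple closed geodesic of phase $\theta$, then $L=L_\gamma$, with
any brane structure, is a band on the cylinder containing $\gamma$.

Let $A$ be a band of phase $\phi$ on a cylinder $C$. There are saddle
connections crossing $C$ once, from one boundary component to the other.
Twisting one of them around $C$ gives such saddle connections whose phases
approach $\phi$, from either side. If $a$ is one of these and has phase slightly
less than $\phi$, its single intersection with the core curve is a non-zero
morphism of degree zero in $\scrA$. By \eqref{Eqn:LES}, it gives a non-zero
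morphism $L_a\to A$. If the phase is slightly greater than $\phi$, we similarly
obtain a non-zero morphism $A\to L_a$.

Suppose that the first Harder-Narasimhan factor of $L$ has phase $\phi>\theta$,
and let $A$ be a stable subobject of that factor. There is a saddle connection
$a$ with a non-zero morphism $L_a\to A$, and with
\[
\max(\theta,\phi-1)<\theta_a\leq\phi.
\]
Indeed, either $A$ is itself a sphere or the previous paragraph applies. The
cone $L'$ of $A\to L$ has phases at most $\phi$, so $\Hom^{-1}(L_a,L')=0$. Hence
the composite $L_a\to A\to L$ is non-zero, which contradicts
\eqref{Eqn:Vanishing}. The dual argument shows that the last factor has phase at
least $\theta$. So $L$ is semistable of phase $\theta$.

Now let $A$ be a stable subobject of $L$. A saddle connection parallel to
$\gamma$ is disjoint from it, so its sphere has no morphisms to $L$. Therefore
$A$ is a band, on some cylinder $C$ parallel to $\gamma$. As above, a saddle
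connection $a$ which crosses $C$, and has phase slightly less than $\theta$,
satisfies $HF^0(L_a,L)\neq0$. So $a$ meets $\gamma$, and hence
$\gamma\subset C$. Then $A$ and $L$ have the same central charge, and $A=L$.
\end{proof}

\subsection{Lagrangian spheres}

\begin{proof}[Proof of Theorem \ref{Thm:Spheres}]
Let $\widetilde L\subset\widetilde Y$ be a lift of the sphere $L$. Each
$\tau_{V_j}$ lifts to the product of the Dehn twists in the disjoint lifts of
$V_j$, and only finitely many of these move a given compact Lagrangian. The
isotopy in \eqref{Eqn:Shift} lifts as well, up to a deck transformation. By
\eqref{Eqn:Cover}, the proof of Proposition \ref{Prop:Generation} then shows
that $\widetilde L$ is split-generated by finitely many matching spheres in
$\widetilde Y$.

These lie over a disc $D\subset\widetilde S$. Choose a chain of $n\geq2$ arcs
joining all the zeroes in $D$. Every arc in $D$ is obtained from one in the
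chain by half-twists, so by \eqref{Eqn:Dehn} the spheres of the chain generate
all matching spheres over $D$. Their endomorphism algebra is intrinsically
formal \cite{ST}. So they generate the finite-dimensional derived category of
the CY$_3$ Ginzburg algebra of type $A_n$. That category is split-closed, and
therefore contains $\widetilde L$.

We recall the argument of \cite{HW} in this case. Call a heart \emph{reachable}
if it is obtained from the standard one by simple tilts. A reachable heart is
the module category of a cluster-tilted algebra of type $A_n$, and its simple
objects are obtained from the chain by spherical twists and shifts \cite{KY,KQ}.
Such a heart has only finitely many torsion classes, so the tilt at any of them
is again reachable. Suppose that the extreme cohomology objects of
$\widetilde L$ with respect to a reachable heart are $H^{-m}$ and $H^0$, with
$m>0$. Then
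\[
\Hom(H^0,H^{-m})=HF^{-m}(\widetilde L,\widetilde L)=0.
\]
Tilting at the torsion class generated by $H^0$ therefore lowers $m$. So a shift
of $\widetilde L$ lies in a reachable heart. Its endomorphism ring is $\Lambda$,
so it becomes simple after tilting at the torsion class which it generates.
Hence $\widetilde L\simeq L_{\widetilde\gamma}$, for a graded embedded arc
$\widetilde\gamma\subset D$.

Since $HF^*(L,L)$ has rank two, \eqref{Eqn:Cover} shows that
$HF^*(L_{\widetilde\gamma},L_{h\widetilde\gamma})=0$ for every $h\neq1$ in
$\pi_1(S)$. The rank of this group is twice the geometric intersection number of
the arcs, where a common end-point counts $1/2$ \cite{KhS}. Straighten
$\widetilde\gamma$ with respect to a complete hyperbolic metric pulled back from
$S\setminus\Zer$. It is then disjoint from all of its translates, so it projects
to an embedded arc $\gamma$, and $L\simeq L_\gamma$.
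\end{proof}

\section{Miscellany}

\subsection{Counting}

By Theorem \ref{Thm:TY} and \eqref{Eqn:Volume}, the following three counts
agree: stable objects of mass at most $R$, up to shift; compact special
Lagrangians, other than multiple covers, with $|\int\Omega_\psi|\leq R$; and
geodesics of length at most $R$. In each count a cylinder contributes once. By
Masur's theorems \cite{Masur}, this number lies between two positive multiples
of $R^2$, for every $\psi$ and all large $R$. For almost every $\psi$ it is
asymptotic to a constant times $R^2$ \cite{EM}.

\subsection{Dynamics}

The isomorphism $\scrM\cong\Stab_\Delta$ is equivariant for the universal cover
of $GL^+(2,\bR)$. So the Teichm\"uller flow on $\Quad_g$ is the diagonal flow on
stability conditions. A closed orbit, with dilatation $\lambda$, gives a graded
symplectomorphism of $Y$ which acts on a stability condition as
$\operatorname{diag}(\lambda,\lambda^{-1})$. Its iterates multiply the mass of
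every non-zero object of $\D\scrF(Y)$ at the exponential rate $\lambda$. This is
because no saddle connection or closed geodesic is parallel to either invariant
foliation.

\subsection{Open directions}\label{Sec:Open}

Our K\"ahler forms are not assumed to be Ricci-flat. By Lemma \ref{Lem:SLag},
the compact special Lagrangians are the same for every invariant K\"ahler form,
but we make no claim about Lagrangian mean curvature flow. The smooth special
Lagrangians over a cylinder are not claimed to exhaust its family of stable
objects. In Joyce's picture \cite{Joyce}, the remaining members should be
supported over the boundary of the cylinder and carry bounding cochains. We have
not treated such objects geometrically, nor Lagrangians which bound discs of
non-zero area.

The threefolds of higher rank in \cite[Section 1.5]{Smith} are also not covered.
The proof of Proposition \ref{Prop:Generation} uses little beyond the scaling
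action on the space of differentials, which is still present in that setting.
The functor $G$, on the other hand, depends on the $SO(3)$-symmetry.

\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux
pervers}, Ast\'erisque 100 (1982).

\bibitem{Bridgeland} T. Bridgeland, \emph{Stability conditions on triangulated
categories}, Ann. of Math. 166 (2007).

\bibitem{BrSm} T. Bridgeland and I. Smith, \emph{Quadratic differentials as
stability conditions}, Publ. Math. IH\'ES 121 (2015).

\bibitem{CHQ} M. Christ, F. Haiden and Y. Qiu, \emph{Perverse schobers,
stability conditions and quadratic differentials II: relative graded Brauer
graph algebras}, arXiv:2407.00154.

\bibitem{DDDHP} D.-E. Diaconescu, R. Dijkgraaf, R. Donagi, C. Hofman and
T. Pantev, \emph{Geometric transitions and integrable systems}, Nuclear Phys. B
752 (2006).

\bibitem{EM} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat surfaces},
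Ergodic Theory Dynam. Systems 21 (2001).

\bibitem{Haiden} F. Haiden, \emph{3-d Calabi-Yau categories for Teichm\"uller
theory}, Duke Math. J. 173 (2024).

\bibitem{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and
stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem{HW} W. Hara and M. Wemyss, \emph{Spherical objects in dimensions two
and three}, arXiv:2205.11552; see also \emph{Spherical and semibrick
classifications}, arXiv:2509.02009.

\bibitem{Joyce} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya
categories of Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean
curvature flow}, EMS Surv. Math. Sci. 2 (2015).

\bibitem{KSW} A. Keating, I. Smith and M. Wemyss, \emph{Splitting symplectic
monodromy}, arXiv:2601.20438.

\bibitem{KY} B. Keller and D. Yang, \emph{Derived equivalences from mutations of
quivers with potential}, Adv. Math. 226 (2011).

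\bibitem{KhS} M. Khovanov and P. Seidel, \emph{Quivers, Floer cohomology, and
braid group actions}, J. Amer. Math. Soc. 15 (2002).

\bibitem{KQ} A. King and Y. Qiu, \emph{Exchange graphs and Ext quivers}, Adv.
Math. 285 (2015).

\bibitem{LeChen} J. Le and X.-W. Chen, \emph{Karoubianness of a triangulated
category}, J. Algebra 310 (2007).

\bibitem{Masur} H. Masur, \emph{Lower bounds for the number of saddle
connections and closed trajectories of a quadratic differential}, in Holomorphic
Functions and Moduli I, Springer (1988); \emph{The growth rate of trajectories
of a quadratic differential}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem{Oh} Y.-G. Oh, \emph{Seidel's long exact sequence on Calabi-Yau
manifolds}, Kyoto J. Math. 51 (2011).

\bibitem{SeidelLES} P. Seidel, \emph{A long exact sequence for symplectic Floer
cohomology}, Topology 42 (2003).

\bibitem{FCPLT} P. Seidel, \emph{Fukaya categories and Picard-Lefschetz theory},
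European Math. Soc. (2008).

\bibitem{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived
categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem{SV} A. Shapere and C. Vafa, \emph{BPS structure of Argyres-Douglas
superconformal theories}, arXiv:hep-th/9910182.

\bibitem{Smith} I. Smith, \emph{Quiver algebras as Fukaya categories}, Geom.
Topol. 19 (2015); arXiv:1309.0452.

\bibitem{Tahar} G. Tahar, \emph{Geometric triangulations and flips}, C. R. Math.
Acad. Sci. Paris 357 (2019).

\bibitem{TY} R. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles
and mean curvature flow}, Comm. Anal. Geom. 10 (2002).

\end{thebibliography}

\end{document}
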